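\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\mx}{{\rm mx}}
\newcommand{\osc}{{\rm osc}\,}
\begin{document}
\title{Singular K\"ahler-Einstein metrics as Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A Ricci limit space is a measured Gromov-Hausdorff limit of smooth manifolds of a fixed dimension with a common lower bound on the Ricci curvature. The structure theory of these spaces is due to Cheeger and Colding \cite{CC1}, \cite{CC2}, and in the K\"ahler case to Cheeger, Colding and Tian \cite{CCT}. Singular K\"ahler-Einstein metrics do not come with such approximations. For conic metrics, Tian and Wang worked around this by carrying out the arguments of Cheeger and Colding on the singular spaces themselves.

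\begin{thm}[\cite{TW}]
Consider conic K\"ahler-Einstein metrics along normal crossing divisors, with cone angles less than $2\pi$, Einstein constants in $[\delta,\delta^{-1}]$ and volumes bounded below. Then the tangent cones of any Gromov-Hausdorff limit are metric cones, and its singular strata satisfy $\mathcal S_{2k+1}=\mathcal S_{2k}$ and $\dim \mathcal S_{2k}\le 2k$.
\end{thm}

This was applied in \cite{LTW} to Fano varieties having a log resolution with nonpositive discrepancies. A divisor of positive discrepancy corresponds to a cone angle larger than $2\pi$, which destroys the lower Ricci bound. Later work therefore aimed at the synthetic condition RCD, which all Ricci limit spaces satisfy. After \cite{Sz}, \cite{FGS} and \cite{dBS}, Guo, Song and Sturm proved

\begin{thm}[\cite{GSS}; see \cite{FS} for pairs]\label{rcd}
The completion of a K\"ahler-Einstein metric with Einstein constant $\lambda$ on an $n$-dimensional compact klt K\"ahler space is a noncollapsed ${\rm RCD}(\lambda,2n)$ space, homeomorphic to the given space.
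\end{thm}

It remains to ask whether these spaces are actual Ricci limit spaces. To our knowledge it is open whether every RCD space is one. In our case smooth K\"ahler approximations meet algebraic obstructions. Noncollapsed polarized limits are algebraic degenerations of the approximating manifolds \cite{LS} (see \cite{DL} for the unpolarized theory), whereas a singularity as simple as $\mathbb C^3/\pm1$ is rigid \cite{Sc}. In this paper we show that positive discrepancies cease to be an obstacle once we allow a conformal factor and two collapsed dimensions.

Let $(X,B)$ be a projective klt pair of dimension $n\ge2$, and put $dd^c=\sqrt{-1}\partial\bar\partial$. A K\"ahler-Einstein metric on $(X,B)$ is a positive current $\omega_X=\theta_0+dd^c\varphi_X$ such that $\theta_0$ is a K\"ahler form, $\varphi_X$ is bounded, and
\begin{equation}\label{ke}
\omega_X^n=e^{-\lambda\varphi_X}\mu_0 .
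\end{equation}
Here $\lambda\in\mathbb R$, and $\mu_0$ is an adapted measure of $(X,B)$ with $\Ric(\mu_0)=\lambda\theta_0+2\pi[B]$. On $X_{\rm reg}\setminus{\rm supp}\,B$ it is a smooth K\"ahler metric with $\Ric(\omega_X)=\lambda\omega_X$ \cite{EGZ}, \cite{BBEGZ}. Let $\hat X$ be the completion of this manifold, with the normalized volume measure.

\begin{thm}\label{three}
Let $\omega_X$ be a K\"ahler-Einstein metric on any projective klt pair of dimension $n\le3$. Then $\hat X$ is a Ricci limit space. It is the limit of closed $(2n+2)$-manifolds with $\Ric\ge\lambda-o(1)$.
\end{thm}

The dimension enters only through the existence of the following kind of resolution.

\begin{defi}\label{tower}
Let $\pi:X'\to X$ be a birational morphism, with $X'$ projective and klt. We say that $\pi$ is of Fano type over $(X,B)$ if there is an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor $\Gamma$ such that $(X,B+\Gamma)$ is klt and
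$$K_{X'}\le\pi^*(K_X+B+\Gamma).$$
A Fano tower of $(X,B)$ is a sequence $Y=X_m\to\cdots\to X_1\to X_0=X$ in which $Y$ is smooth, $X_1$ is of Fano type over $(X,B)$, and $X_j$ is of Fano type over $(X_{j-1},0)$ for $j\ge2$.
\end{defi}

The resolutions of \cite{LTW} are the case $m=1$, $\Gamma=0$. Resolutions of Fano type in one step are used in \cite{Sz} and \cite{BJT} to construct approximations of constant scalar curvature. Definition \ref{tower} puts no restriction on the signs of the discrepancies or on the centers of the divisors.

\begin{thm}\label{main}
Let $\omega_X$ be a K\"ahler-Einstein metric on a projective klt pair of any dimension $n\ge2$ which has a Fano tower. Then there are a resolution $Y\to X$ and smooth Riemannian metrics $h_i$ on $Y\times S^2$ such that
$$\Ric(h_i)\ge(\lambda-o(1))\,h_i\quad\text{and}\quad (Y\times S^2,h_i)\to\hat X$$
in the measured Gromov-Hausdorff topology.
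\end{thm}

Besides all pairs of dimension at most three, this covers in every dimension quotient singularities, $\mathbb Q$-Gorenstein toric varieties and cones over arbitrary Fano manifolds (Proposition \ref{exist}). We do not prove that every klt pair of dimension at least four has a Fano tower. This algebraic statement is all that is missing for the general projective case. Theorem \ref{main} will follow from a result on K\"ahler metrics.

\begin{thm}\label{spectral}
In the situation of Theorem \ref{main}, there are smooth K\"ahler metrics $\omega_i$ on $Y$ and smooth functions $V_i\ge0$ with $\Ric(\omega_i)\ge(\lambda-V_i)\omega_i$ and
\begin{equation}\label{formsmall}
\int_YV_i\zeta^2\,\omega_i^n\le\delta_i\int_Y(|\nabla\zeta|^2+\zeta^2)\,\omega_i^n\quad\text{for all }\zeta\in C^\infty(Y),\qquad\delta_i\to0 .
\end{equation}
The volume forms $\omega_i^n$ are bounded in $L^p(Y)$ for some $p>1$ and converge to $\omega_X^n$ in $L^1$. On a Zariski open set, $\omega_i\to\omega_X$ in $L^1_{\rm loc}$.
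\end{thm}

The idea is as follows. To cancel a positive discrepancy, the Ricci current must acquire a definite Lelong number along a subvariety of codimension at least two. Far from this subvariety the Ricci current must remain unchanged. We spread the transition over a very large number of scales, so that the negative curvature it creates is a small multiple of a Hardy weight. The scales have to be measured in the unknown metric. We measure them by the solution $w$ of a Bellman equation, which we couple to the Monge-Amp\`ere equation. The Hardy inequality then holds by construction, and the work lies in showing that $w$ is large only on a small set. No information on tangent cones is needed, and Theorem \ref{rcd} is not used.

The last step, from \eqref{formsmall} to a pointwise bound, uses known ideas. These are the time change of Han and Sturm \cite{HS}, as applied to Kato bounds by Carron, Mondello and Tewodrose \cite{CMT}, and warping with a small sphere \cite{CC2}, \cite{Lo}. An earlier use of a warped $S^2$ to perform blow-ups under a lower Ricci bound is the explicit construction of Hupp, Naber and Wang \cite{HNW} at points of four-manifolds.

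\section{Fano towers}

\begin{prop}\label{exist}
A projective klt pair $(X,B)$ has a Fano tower in each of the following cases:

\noindent i) $\dim X\le3$;

\noindent ii) $K_X$ is $\mathbb Q$-Cartier, and there are a resolution $Y\to X$ and a klt pair $(Y,B')$ with $-(K_Y+B')$ nef over $X$;

\noindent iii) $X$ has quotient singularities.
\end{prop}

\begin{proof}
Suppose that $K_X$ is $\mathbb Q$-Cartier. Then the identity is of Fano type over $(X,B)$, so we may drop $B$. Let $\pi:X'\to X$ be birational with $X'$ klt, and let $(X',B')$ be a klt pair with $-(K_{X'}+B')$ $\pi$-nef. By the base point free theorem we can enlarge $B'$ to a klt boundary $B''$ with $K_{X'}+B''\sim_{\mathbb Q,\pi}0$. Then $\Gamma=\pi_*B''$ shows that $\pi$ is of Fano type over $(X,0)$. This proves ii).

For i), let $X_1$ be a $\mathbb Q$-factorial terminalization of $(X,B)$ \cite[Corollary 1.4.3]{BCHM}. It is of Fano type with $\Gamma=0$, and it is smooth if $n=2$. By a theorem of J. A. Chen \cite{Ch}, every terminal threefold singularity is resolved by a sequence of weighted blow-ups of points, each of which is a divisorial contraction between terminal threefolds. These blow up ideals supported at points, so they are projective. For each of them $-K$ is relatively ample, and the first paragraph applies.

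For iii), write $X$ as the coarse space of a smooth orbifold. By \cite{BR}, a sequence of blow-ups of smooth centers and root constructions makes the coarse space smooth. Root constructions do not change the coarse space. For a blow-up, the first paragraph applies with $B'$ the orbifold boundary.
\end{proof}

From now on we fix a Fano tower, and put $B_0=B$ and $B_j=0$ for $j\ge1$. For $j\ge1$ let $\mu_j$ be an adapted measure of $X_j$. Thus $dV=\mu_m$ is a smooth volume form on $Y$. Let $\eta_j$ be a multiple of a Fubini-Study form on $X_j$, with $\eta_0\le\theta_0$. All these objects are pulled back to $Y$. Put
$$\Lambda_j=\log(\mu_{j-1}/\mu_j).$$

\begin{lem}\label{weights}
After extending the tower by blow-ups of smooth centers, there are a constant $A$, functions $L_j\le-2$ and proper analytic subsets $\Sigma_j\subset Y$, $1\le j\le m$, with the following properties.

\noindent i) $dd^cL_j=\Theta_j+2\pi[E_j]$, where $\Theta_j\ge-A\eta_{j-1}$ is smooth and $E_j$ is an effective $\mathbb Q$-divisor supported in $\Sigma_j$. The image of $E_j$ in $X_{j-1}$ has codimension at least two.

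\noindent ii) $e^{-L_j}\mu_{j-1}/dV\in L^{2p-1}(dV)$ for some $p>1$.

\noindent iii) Outside $\Sigma_j$, $\Lambda_j$ is smooth and $dd^c\Lambda_j\ge-A(\eta_{j-1}+\eta_j)$. Moreover, $L_j-\Lambda_j\to-\infty$ at $\Sigma_j$.
\end{lem}

\begin{proof}
Let $Z\subset X_{j-1}$ be the set over which $\pi:X_j\to X_{j-1}$ is not an isomorphism. It has codimension at least two. Let $\Sigma_j$ be the preimage of $Z\cup{\rm supp}\,B_{j-1}$. Take $\Gamma$ as in Definition \ref{tower}, and enlarge it slightly so that its support contains $Z$. Choose $r$ with $r\Gamma$ Cartier, and put $\mathfrak a=\mathcal O(-r\Gamma)+\mathcal I_Z^N$ with $N$ large. The zero set of $\mathfrak a$ is $Z$. Every local section $\sigma$ of $\mathfrak a$ satisfies
$$\pi^*{\rm div}\,\sigma\ge r\big(K_{X_j}-\pi^*(K_{X_{j-1}}+B_{j-1})\big).$$
Let $\sigma_\nu$ generate a twist of $\mathfrak a$ by an ample line bundle, and put $L'=\frac1r\log\sum|\sigma_\nu|^2$. Then $L'\le\Lambda_j+C$. We take $L_j=(1+\epsilon)L'-C$ for a small rational $\epsilon>0$.

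Since $\mathfrak a\supset\mathcal O(-r\Gamma)$, the klt condition gives ii). Over $Z$ we have $L_j-\Lambda_j\le\epsilon L'+C\to-\infty$. At the other points of $\Sigma_j$ we have $\Lambda_j\to+\infty$. This gives iii). Property i) holds as soon as $\mathfrak a\cdot\mathcal O_Y$ is invertible, which we achieve by further blow-ups of smooth centers. For such a blow-up, with center $Z$ of codimension $r'\ge2$, we use $\mathfrak a=\mathcal I_Z$ and the exponent $r'-\frac12$.
\end{proof}

The set $Y^\circ=Y\setminus\bigcup\Sigma_j$ is identified with a Zariski open subset of $X_{\rm reg}\setminus{\rm supp}\,B$. The completion of $(Y^\circ,\omega_X)$ is $\hat X$.

\section{The Monge-Amp\`ere equation}

We write $\Delta$, $\nabla$ for the Riemannian operators of the metric $\omega$ under consideration. Unless another measure is shown, $\vol$, integrals and norms refer to $\omega^n$. Put $\|\zeta\|_{1,2}^2=\int(|\nabla\zeta|^2+\zeta^2)$. Let $\mx$ be a regularized maximum. It is smooth, convex and nondecreasing, it commutes with adding constants, it lies between $\max$ and $\max+1$, and $\mx(x,y)=\max(x,y)$ if $|x-y|\ge1$. Let $\chi:\mathbb R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We fix
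$$q=n+1,\qquad\gamma=\tfrac1{100},\qquad a=\tfrac{\gamma}{12},\qquad\beta=|\lambda|+1 .$$
We also fix $K_0\ge1$ so large that for all $j$ and all $k\ge1$,
\begin{equation}\label{K0}
dV\big(\{L_j<1-K_0\log k\}\big)^{1-1/p}\le Ck^{-2q}.
\end{equation}

Choose a $\theta_0$-psh function $\tau\le0$ on $X$ which is smooth on $Y^\circ$ and tends to $-\infty$ at its complement. For $0<\delta<1$ put
$$\rho=\mx\big((1-\delta)\varphi_X+\delta\tau,\,-\|\varphi_X\|_\infty-2\big).$$
This function is smooth, $\theta_0$-psh and bounded independently of $\delta$. It converges to $\varphi_X$ in $C^\infty_{\rm loc}(Y^\circ)$ as $\delta\to0$.

To the $j$-th step of the tower we attach five parameters
$$\sigma_j,\quad N_j,\quad k_j,\quad t_j,\quad M_j .$$
Put $t_0=1$ and $k_{j,i}=k_j^{2^{i-1}}$ for $1\le i\le N_j$. We always assume that $\sigma_j>0$ is smaller than a dimensional constant, and that
\begin{equation}\label{param}
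k_j^a\ge2,\qquad k_jt_{j-1}\ge2A,\qquad 0<t_j\le\min(t_{j-1},1/k_{j,N_j}).
\end{equation}
We also assume that $M_j$ is so large that
$$U_j'=\{\Lambda_j-L_j>M_j-1\}$$
misses a fixed ball $B_*\Subset Y^\circ$. The form $\theta=\theta_0+\sum_{j\ge1}t_j\eta_j$ is K\"ahler on $Y$. For a K\"ahler metric $\omega=\theta+dd^c\varphi$ with $\varphi\in C^{2,\alpha}$, put
$$e_j=\tr_\omega(\eta_0+\cdots+\eta_j).$$
We now associate with $\omega$ a function $\Psi_j$, in three steps. The index $j$ is omitted where possible, so that $k_i$ means $k_{j,i}$.

First, put
$$P_i=\sup\{v\in{\rm PSH}(Y,k_i\omega+\Theta):v\le-L\},\qquad h_i=L+P_i\le0,\qquad D_i=\{h_i<0\}.$$
By \eqref{param}, $k_i\theta+\Theta$ is K\"ahler. The function $P_i$ is bounded in terms of the parameters and $\osc\varphi$. So we may truncate the obstacle near $E$, and $P_i\in C^{1,1}$ by \cite{Be}, \cite{CZ}.

Second, let $G$ and $w$ be the solutions of
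\begin{align}
G-\Delta G&=1+b,& b&=\sum_ik_i^{7/4}\,1_{D_i},\label{G}\\
w-\Delta w-\sigma|dd^cw|_\omega&=1+s,& s&=\sum_ik_i^{1+3a}\min(1,k_i^{-1/2}G)\,1_{D_i}.\label{w}
\end{align}
Equation \eqref{w} is a uniformly elliptic Bellman equation with H\"older coefficients. It has a unique solution, which lies in $W^{2,r}$ for all $r<\infty$ \cite{Ca}, \cite{CCKS}. By the maximum principle, $G\ge1$ and $1\le w\le1+\sup s$.

Third, put $T_i=K_0\log k_i$ and
\begin{align*}
L^{(i)}&=\mx(L,-T_i),&\chi_i&=\chi\Big(\frac{\log w}{a\log k_i}\Big),\\
\psi&=\frac1N\sum_{i=1}^N\mx\big(L,\ \chi_i(L^{(i)}-1)+h_i\big),&\Psi_j&=\mx(\psi,\Lambda_j-M_j).
\end{align*}
We have $L\le\psi\le1$ and $\psi\le L+C$, where $C$ depends on the parameters and $\osc\varphi$. By Lemma \ref{weights} iii), $\Psi_j-\Lambda_j=-M_j$ near $\Sigma_j$. Hence $\Psi_j-\Lambda_j\in W^{2,r}(Y)$ for all $r$, and $\Psi_j-\Lambda_j\ge-M_j$. Put
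$$U_j=\{w>2\}\cup\bigcup_iD_i .$$
Then $\psi=0$ outside $U_j$, and $\Psi_j=\psi$ outside $U_j'$. Our equation is
\begin{equation}\label{MA}
\omega^n=e^{\beta\varphi-(\lambda+\beta)\rho-\sum\Psi_j}\mu_0=e^{\beta\varphi-Q}dV,\qquad Q=(\lambda+\beta)\rho+\sum_j(\Psi_j-\Lambda_j).
\end{equation}

\begin{prop}\label{solve}
Equation \eqref{MA} has a solution with $\omega>0$ and $\varphi\in W^{4,r}(Y)$ for all $r<\infty$.
\end{prop}

We first prove two lemmas. Their constants do not depend on $\omega$, $\delta$ or the parameters.

\begin{lem}\label{droplet}
The number $\vol(D_i)$ depends only on the class of $\omega$, and $\vol(D_i)\le Ck_i^{-2}$. Outside $\Sigma_j$ we have $dd^ch_i\ge-k_i1_{D_i}\omega$ almost everywhere.
\end{lem}

\begin{proof}
We have $dd^ch_i=\Theta+dd^cP_i\ge-k_i\omega$, and $dd^ch_i=0$ almost everywhere on $\{h_i=0\}$. So the measure $(k_i\omega+\Theta+dd^cP_i)^n$, which vanishes on $D_i$, equals $(k_i\omega)^n$ on the complement of $D_i$. Therefore
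$$\vol(D_i)=\int\theta^n-\int(\theta+k_i^{-1}\Theta)^n=\frac{2\pi n}{k_i}\int_{E}\theta^{n-1}+O(k_i^{-2}).$$
The form $\theta_0+\sum_{1\le l<j}t_l\eta_l$ comes from $X_{j-1}$, where the image of $E$ has dimension at most $n-2$. Hence $\int_E\theta^{n-1}\le Ct_j\le C/k_i$.
\end{proof}

Put $L_*=\mx(L,-T_N-2)\le-1$ and $\Omega_i=\{L<1-T_i\}$. For suitable constants $C$, $C'$, $C''$ define
\begin{align}
H_j&=\frac CN\Big(\frac{|dd^cw|+s}w+|\nabla\log w|^2+\frac bG+\frac{|\nabla L_*|^2}{L_*^2}-C'e_{j-1}\Big),\label{H}\\
R_j&=\sum_ik_i1_{\Omega_i}+C''e_{j-1}\Big(1_{U_j}+\frac1N\Big)+C''e_j1_{U_j'} .\label{R}
\end{align}

\begin{lem}\label{hessian}
We have $H_j+R_j\ge0$ and $dd^c\Psi_j\ge-(H_j+R_j)\omega$ almost everywhere outside $\Sigma_j$. Moreover, for all $\zeta$,
\begin{equation}\label{hardy}
\int H_j\zeta^2\le\frac{C}{N_j\sigma_j}\|\zeta\|_{1,2}^2,\qquad\int|\nabla\log G|^2\zeta^2\le4\|\zeta\|_{1,2}^2 .
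\end{equation}
\end{lem}

\begin{proof}
Put $y_i=\chi_i(L^{(i)}-1)+h_i$. By convexity, $dd^c\mx(L,y_i)$ dominates a convex combination of $dd^cL$ and $dd^cy_i$. Where $\chi_i=1$ and $L\ge1-T_i$, we have $y_i\le L-1$. So the coefficient of $dd^cy_i$ vanishes outside $\{w<k_i^{2a}\}\cup\Omega_i$. We have
$$dd^cy_i=\chi_i\,dd^cL^{(i)}+(L^{(i)}-1)\,dd^c\chi_i+2\,{\rm Re}\big(\sqrt{-1}\,\partial\chi_i\wedge\bar\partial L^{(i)}\big)+dd^ch_i .$$
The first term and $dd^cL$ are at least $-Ae_{j-1}\omega$.

The second and third terms vanish almost everywhere outside $I_i=\{k_i^a<w<k_i^{2a}\}$. The sets $I_i$ are disjoint, since $k_{i+1}=k_i^2$. We have
$$|L^{(i)}-1|\le T_i+1,\qquad|\nabla L^{(i)}|\le(T_i+1)\frac{|\nabla L_*|}{|L_*|},$$
while each derivative of $\chi_i$ carries a factor $1/\log k_i=K_0/T_i$. So these two terms are at least
$$-C\,1_{I_i}\Big(\frac{|dd^cw|}w+|\nabla\log w|^2+\frac{|\nabla L_*|^2}{L_*^2}\Big)\omega .$$

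For the last term, consider a point of $D_i\cap\{w<k_i^{2a}\}$. If $G\le k_i^{1/2}$ there, then $k_i\le k_i^{-1/4}\,b/G$. Otherwise $s\ge k_i^{1+3a}$, so $k_i\le k_i^{-a}s/w$. On $\Omega_i$ we simply use $dd^ch_i\ge-k_i\omega$.

Now average over $i$. We use $\sum k_i^{-a}\le1$, and $dd^c\psi=0$ almost everywhere outside $U_j$. The remaining maximum in $\Psi_j$ matters only on $U_j'$, where Lemma \ref{weights} iii) applies. This proves the first assertion, provided that $C''\ge CC'$ is large enough.

For $f>0$, integration by parts gives $\int(-\Delta f/f)\zeta^2\le\int|\nabla\zeta|^2$. Applied to $f^{1/2}$, this becomes
$$\int\Big(-\frac{2\Delta f}f+|\nabla\log f|^2\Big)\zeta^2\le4\int|\nabla\zeta|^2 .$$
We take $f=G$, $f=w$ and $f=-L_*$. By \eqref{G}, \eqref{w} and $\Delta L_*\ge-2Ae_{j-1}$, we obtain \eqref{hardy} with $C'=4A$.
\end{proof}

We will use the Chern-Lu inequality for the map from $Y$ to the product of the projective spaces which define $\eta_0,\dots,\eta_l$. If $\Ric(\omega)\ge-V\omega$ with $V\ge0$, it gives
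\begin{equation}\label{CL}
\Delta\log(1+e_l)\ge-2V-Ce_l .
\end{equation}
We also have
\begin{equation}\label{pot}
\Delta\varphi=2n-2\tr_\omega\theta\le2n-2t_le_l .
\end{equation}

\begin{proof}[Proof of Proposition \ref{solve}]
In this proof the constants may depend on the parameters. Given $F\in C^1(Y)$, solve
$$(\theta+dd^c\varphi)^n=e^{F+c}dV,\qquad\int\varphi\,dV=0,$$
for $\varphi$ and the constant $c$. By \cite{CH}, the $W^{3,r}$ norms of $\varphi$ and a positive lower bound for $\omega$ are controlled by $\|F\|_{C^1}$. Put $\mathcal T(F)=\beta\varphi-Q$. Since $Q$ depends only on $\omega$, a fixed point of $\mathcal T$ solves \eqref{MA} after we add $c/\beta$ to $\varphi$.

The map $\mathcal T$ sends bounded sets of $C^1$ to bounded sets of $W^{2,r}$. It is also continuous. Indeed, if $F_\nu\to F$, then the metrics and the envelopes converge uniformly, so $1_{D_i}\le\liminf1_{D_{i,\nu}}$. By Lemma \ref{droplet} the volumes are equal, so the characteristic functions converge in $L^1$. The functions $G$ and $w$ then converge by compactness and uniqueness.

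By the Leray-Schauder theorem, it suffices to bound the solutions of $F=\kappa\mathcal T(F)$, $0\le\kappa\le1$. Such an $F$ lies in $W^{2,r}$, so $\varphi\in W^{4,r}$. We have $Q\ge-C$ on $Y$ and $Q\le C$ on $B_*$. Integrating the equation over $B_*$ gives $\kappa\beta\sup\varphi+c\le C$, by the compactness of sup-normalized $\theta$-psh functions. So the density of $\omega^n$ is bounded above, and $\osc\varphi\le C$. Hence $Q$ is bounded, the density is also bounded below, and $\Psi_j-\Lambda_j$ is constant on a neighborhood of $\Sigma_j$ of definite size.

Equation \eqref{w} gives
$$\frac{|dd^cw|}w+|\nabla\log w|^2\le\sigma^{-1}(1-\Delta\log w).$$
The functions $b/G$ and $s/w$ are bounded. So Lemma \ref{hessian} shows that $\Ric(\omega)\ge-V\omega$ with
$$V=C_1\sum_j(1-\Delta\log w_j)+C(1+e_m).$$
By \eqref{CL} and \eqref{pot}, for large $C_2$ the function
$$u=\log(1+e_m)-2C_1\sum_j\log w_j-C_2\varphi$$
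satisfies $\Delta u\ge e_m-C$. Since $\varphi$ and $\log w_j$ are bounded, the weak maximum principle gives $e_m\le C$. Thus $\omega$ is uniformly equivalent to $\theta$.

Now $w_j$ is bounded in $C^\alpha$ by the Krylov-Safonov estimate. The envelopes are bounded in $C^\alpha$ by \cite{Ko}, because their Monge-Amp\`ere measures have bounded densities. So $F$ is bounded in $C^\alpha$, and $\varphi$ is bounded in $C^{2,\alpha'}$ by \cite{Wa}. It follows that $F=\kappa\mathcal T(F)$ is bounded in $W^{2,r}$, hence in $C^1$.
\end{proof}

Let $\omega$ be a solution of \eqref{MA}. Its Ricci form lies in $L^r$. Since $\theta\ge\theta_0$, almost everywhere we have
$$\Ric(\omega)\ge(\lambda+\beta)(\theta_0+dd^c\rho)-\beta\omega+\sum_jdd^c\Psi_j .$$
Let $\ell\ge0$ be the least eigenvalue of $\theta_0+dd^c\rho$ with respect to $\omega$, and put $V_0=(\lambda+\beta)(1-\ell)_+$. Then
\begin{equation}\label{ricci}
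\Ric(\omega)\ge\Big(\lambda-V_0-\sum_j(H_j+R_j)\Big)\omega,\qquad0\le V_0\le\lambda+\beta .
\end{equation}

\section{Spectral Ricci bound}

In this section we choose the parameters. Put $f=\omega^n/dV$ and $\tilde U_j=U_j\cup U_j'$.

\begin{prop}\label{choice}
For every small $\delta>0$ there are parameters, with $t_1\le\delta$ and $M_j\ge1/\delta$, such that every solution of \eqref{MA} satisfies
$$\|f\|_{L^p(dV)}+\|\varphi\|_\infty\le C,\qquad\vol(\tilde U_j)\le\delta,\qquad\int\sum_j(H_j+R_j)\zeta^2\le2m\delta\,\|\zeta\|_{1,2}^2 .$$
The constant $C$ does not depend on $\delta$.
\end{prop}

We use two known estimates, which need no curvature hypothesis and are uniform in the $t_j$. A bound on $\|f\|_{L^p(dV)}$ implies a bound on $\osc\varphi$ \cite{EGZ}, \cite{DP}, \cite{BEGZ}. It also implies the Sobolev inequality
\begin{equation}\label{sobolev}
\|\zeta\|_{2r}^2\le S\,\|\zeta\|_{1,2}^2
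\end{equation}
for any fixed $1<r<\frac n{n-1}$ \cite{GPSS1}, \cite{GPSS2}, \cite{GT}. We fix $r>\frac q{q-1}$ and enlarge $S$ so that
\begin{equation}\label{Lq}
\int V\zeta^2\le S\,\|V\|_q\,\|\zeta\|_{1,2}^2 .
\end{equation}
These estimates, and the integrations by parts below, extend to metrics of class $W^{2,r'}$, $r'$ large, by approximation. We need two more lemmas.

\begin{lem}\label{trace}
Suppose that $\osc\varphi\le K$ and $\Ric(\omega)\ge-(V+Ke_l)\omega$, where $V+Ke_l\ge0$ and
$$\int V\zeta^2\le\frac1q\|\zeta\|_{1,2}^2+K\int\zeta^2 .$$
Then $\|e_l\|_{q+1}\le C(K,t_l)$.
\end{lem}

\begin{proof}
By \eqref{CL} and \eqref{pot}, the function $u=\log(1+e_l)-C_1\varphi$ satisfies $\Delta u\ge e_l-2V-C$ if $C_1=C_1(K,t_l)$ is large. Multiply by $e^{qu}$, and use the hypothesis with $\zeta=e^{qu/2}$:
$$q\int|\nabla u|^2e^{qu}+\int e_le^{qu}\le\frac q2\int|\nabla u|^2e^{qu}+C\int e^{qu}.$$
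Hence $\int(1+e_l)^{q+1}\le C\int(1+e_l)^q$, and the lemma follows from H\"older's inequality.
\end{proof}

The next lemma is a weighted Calder\'on-Zygmund inequality. For a center of codimension two, the $L^2$ norm of the source $s$ is not small, and the weight supplies the missing power of $k$.

\begin{lem}\label{CZ}
Suppose that $\Ric(\omega)\ge-V\omega$ with
$$\int V\zeta^2\le\frac1{10}\|\zeta\|_{1,2}^2+K\int\zeta^2 .$$
Let $G$ be as in \eqref{G}, and put $W=G^{-\gamma}$. Then for every $z\in W^{2,2}(Y)$,
$$\|Wz\|_2+\|W\nabla^2z\|_2\le C(K)\,\|W(z-\Delta z)\|_2 .$$
\end{lem}

\begin{proof}
By \eqref{hardy}, $\|u\nabla W\|_2\le2\gamma\|Wu\|_{1,2}$ for every $u$. It follows that
\begin{equation}\label{weight}
\|u\nabla W\|_2\le3\gamma\big(\|W\nabla u\|_2+\|Wu\|_2\big).
\end{equation}
Put $y=z-\Delta z$. Multiplying by $W^2z$ and using \eqref{weight} with $u=z$, we get
$$\|Wz\|_2+\|W\nabla z\|_2\le C\|Wy\|_2 .$$
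Hence also $\|W\Delta z\|_2\le C\|Wy\|_2$. The Bochner formula gives
\begin{align*}
\int W^2\big(|\nabla^2z|^2+\Ric(\nabla z,\nabla z)\big)={}&\int W^2(\Delta z)^2\\
&+2\int W\big(\Delta z\,\langle\nabla W,\nabla z\rangle-\nabla^2z(\nabla W,\nabla z)\big).
\end{align*}
Apply \eqref{weight} with $u=|\nabla z|$, and the hypothesis with $\zeta=W|\nabla z|$. We obtain
$$\|W\nabla^2z\|_2^2\le\tfrac12\|W\nabla^2z\|_2^2+C(K)\big(\|W\Delta z\|_2^2+\|W\nabla z\|_2^2\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{choice}]
We may assume that $4m\delta\le\frac1{100q}$. The parameters are chosen for $j=1,\dots,m$ successively, and for each $j$ in the order $\sigma_j,N_j,k_j,t_j,M_j$. We write $C_j$ for constants which depend only on $\delta$ and on the parameters with index less than $j$. We will prove the following statement, where $\epsilon_j\in(0,\delta]$ is a constant of the same kind:
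\begin{equation}\label{Pj}
\vol(\tilde U_j)\le\epsilon_j,\qquad\|R_j\|_q\le\epsilon_j .
\end{equation}
The proof is by descending induction on $j$. We always take $N_j\sigma_j\ge C/\delta$, so that \eqref{hardy} gives
\begin{equation}\label{Hsmall}
\int H_j\zeta^2\le\delta\|\zeta\|_{1,2}^2\quad\text{for all }j .
\end{equation}

\smallskip
\noindent\emph{Step 1: the density, and the choice of $\epsilon_j$.} On $B_*$ we have $\Psi_j\le1$. Integrating \eqref{MA} over $B_*$ gives $\sup\varphi\le C$. Put $F_0=\sum_le^{-L_l}\mu_{l-1}/dV\in L^{2p-1}(dV)$. Outside $\bigcup_{l>j}\tilde U_l$ we have $\Psi_l=0$ for all $l>j$. Moreover, $\Psi_j\ge L_j$ and $\Psi_l-\Lambda_l\ge-M_l$ for $l<j$. So on this set
$$f\le Ce^{M_1+\cdots+M_{j-1}}F_0\le C_jF_0 .$$
Outside all the $\tilde U_l$ we have $f\le CF_0$. By the Cauchy-Schwarz inequality,
$$\int_{\tilde U_j\setminus\bigcup_{l>j}\tilde U_l}f^p\,dV\le\vol(\tilde U_j)^{1/2}\Big(\int(C_jF_0)^{2p-1}dV\Big)^{1/2}.$$
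We require $\epsilon_j$ to be so small that the right side is at most $1$ when \eqref{Pj} holds. Then \eqref{Pj} for all indices $l>j$ implies
\begin{equation}\label{level}
\|f\|_{L^p(dV)}\le C_j,\qquad\osc\varphi\le C_j,\qquad S\le S_j,
\end{equation}
where $S_j$ is a constant of type $C_j$. If \eqref{Pj} holds for all indices, then \eqref{level} holds with constants $C_0$, $S_0$ which do not depend on $\delta$. We also require $\epsilon_j\max_{0\le l\le j}S_l\le\delta$.

Now fix $j$ and assume \eqref{Pj} for all $l>j$. Then \eqref{level} holds, and by \eqref{Lq},
\begin{equation}\label{Rsmall}
\int R_l\zeta^2\le\delta\|\zeta\|_{1,2}^2\quad\text{for }l>j .
\end{equation}

\smallskip
\noindent\emph{Step 2: the first and last terms of $R_j$.} By \eqref{K0} and \eqref{level}, $\vol(\Omega_i)\le C_jk_{j,i}^{-2q}$. So the first term of \eqref{R} has $L^q$ norm at most $C_j/k_j$. This is at most $\epsilon_j/3$ if $k_j$ is large.

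For $l\le j$ we have $R_l\le Ce_j+\sum_ik_{l,i}$. Hence \eqref{ricci}, \eqref{Hsmall} and \eqref{Rsmall} allow us to apply Lemma \ref{trace} to $e_j$. The resulting bound on $\|e_j\|_{q+1}$ depends on $N_j$, $k_j$, $t_j$ and the earlier parameters, but not on $M_j$. The set $U_j'$ does not depend on the solution, and $dV(U_j')\to0$ as $M_j\to\infty$. So for large $M_j$ we have $\vol(U_j')\le\epsilon_j/2$, and the last term of \eqref{R} has $L^q$ norm at most $\epsilon_j/3$.

\smallskip
\noindent\emph{Step 3: the trace $e_{j-1}$.} By Step 2 and \eqref{Lq}, the first and last terms of $R_j$ together satisfy the bound \eqref{Rsmall}. The middle term of $R_j$ and the functions $R_l$, $l<j$, are at most $Ce_{j-1}+C_j$. So Lemma \ref{trace} gives
\begin{equation}\label{ebound}
\|e_{j-1}\|_{q+1}\le C_j .
\end{equation}
Write $e_{j-1}\le K+e_{j-1}1_{\{e_{j-1}>K\}}$. The last function has $L^q$ norm at most $C_jK^{-1/q}$. Taking $K$ large and using \eqref{Lq} again, we see that the hypothesis of Lemma \ref{CZ} holds with a constant $C_j$.

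\smallskip
\noindent\emph{Step 4: the set $U_j$.} Put $z=w-1$. Then $z-\Delta z=s+\sigma_j|dd^cz|$, and Lemma \ref{CZ} gives
$$\|Wz\|_2+\|W\nabla^2z\|_2\le C_j\big(\|Ws\|_2+\sigma_j\|W\nabla^2z\|_2\big).$$
We choose $\sigma_j\le1/(2C_j)$. This is allowed, because $C_j$ involves only earlier parameters. Since $G^{-2\gamma}\min(1,k^{-1/2}G)^2\le k^{-\gamma}$, Lemma \ref{droplet} gives
$$\|Ws\|_2\le C\sum_ik_{j,i}^{\,3a-\gamma/2}\le Ck_j^{-\gamma/4}.$$
By the same lemma, $\int G=\int(1+b)\le C$. Therefore
$$\vol\{w>2\}\le\vol\{G>k_j^{1/8}\}+k_j^{\gamma/4}\|Wz\|_2^2\le C_jk_j^{-\gamma/4}.$$
Together with Lemma \ref{droplet}, this gives $\vol(U_j)\le C_jk_j^{-\gamma/4}$. By \eqref{ebound}, the middle term of \eqref{R} has $L^q$ norm at most
$$C_j\Big(\vol(U_j)^{\frac1{q(q+1)}}+\frac1{N_j}\Big).$$
Taking $N_j$ and then $k_j$ large, we obtain \eqref{Pj}. Each condition imposed on a parameter involves only parameters which precede it, so the choices are consistent.

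\smallskip
Once \eqref{Pj} holds for all $j$, we have \eqref{level} with $C_0$, $S_0$, and \eqref{Rsmall} holds for all $l$. Finally, the complement of $\bigcup\tilde U_j$ carries at least half of the volume, and $\omega^n\le Ce^{\beta\sup\varphi}\mu_0$ there. So $\sup\varphi\ge-C$.
\end{proof}

\section{Convergence to the singular space}

\subsection{K\"ahler approximation}

\begin{proof}[Proof of Theorem \ref{spectral}]
Let $\delta\to0$ along a sequence, and let $\omega_i=\theta_i+dd^c\varphi_i$ be solutions given by Propositions \ref{solve} and \ref{choice}. Then $\theta_i\to\theta_0$. After passing to a subsequence, $\varphi_i$ converges in $L^1$ to a bounded $\theta_0$-psh function $\varphi$.

A compact subset of $Y^\circ$ eventually misses all the $U_j'$. On it we then have $\Psi_j\le1$, so $\omega_i^n\ge c\,dV$. Since $\vol(\tilde U_j)\to0$, it follows that $\Psi_j\to0$ in measure. By the $L^p$ bound,
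$$\omega_i^n\to\mu:=e^{\beta\varphi-(\lambda+\beta)\varphi_X}\mu_0\quad\text{in }L^1 .$$
By the concavity of $\det^{1/n}$, the weak limit satisfies $(\theta_0+dd^c\varphi)^n\ge\mu$. The total masses agree, so equality holds. By \eqref{ke}, $\varphi_X$ solves the same equation. Its bounded solution is unique because $\beta>0$ \cite{EGZ}. Thus $\varphi=\varphi_X$.

On $Y^\circ$, let $A_i$ be the endomorphism which represents $\omega_i$ with respect to $\omega_X$. Then $\tr A_i\to n$ weakly, and $\det A_i\to1$ in $L^1_{\rm loc}$. So the nonnegative functions $\tr A_i-n(\det A_i)^{1/n}$ tend to $0$ in $L^1_{\rm loc}$. This forces $A_i\to{\rm Id}$ in measure, and then in $L^1_{\rm loc}$.

Since $\theta_0+dd^c\rho\to\omega_X$ on $Y^\circ$, the bounded function $V_0$ in \eqref{ricci} tends to $0$ in measure. Hence $\|V_0\|_q\to0$. By \eqref{Lq} and Proposition \ref{choice}, the function $V_0+\sum(H_j+R_j)$ satisfies \eqref{formsmall}.

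It remains to make the metrics smooth. For fixed $i$, approximate $\log(\omega_i^n/dV)$ by smooth functions in $W^{2,r'}$, with $r'$ large, and solve the Calabi conjecture in the class of $\omega_i$. The metrics converge uniformly to $\omega_i$ by \cite{CH}, and their Ricci forms converge in $L^{r'}$. So a sufficiently close approximation has the same properties, with a slightly larger $\delta_i$. For $V_i$ we take a smooth function slightly larger than the positive part of $\lambda$ minus the least Ricci eigenvalue.
\end{proof}

We record three more properties of this sequence. The Sobolev inequality \eqref{sobolev} holds uniformly. The densities $\omega_i^n/dV$ have uniform positive lower bounds on compact subsets of $Y^\circ$. Finally,
\begin{equation}\label{energy}
\theta_0\wedge\omega_i^{n-1}\to\theta_0\wedge\omega_X^{n-1}\quad\text{in }L^1(Y).
\end{equation}
Indeed, these nonnegative forms converge in measure, and their integrals converge to $\int\theta_0^n=\int_{Y^\circ}\theta_0\wedge\omega_X^{n-1}$.

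\subsection{Riemannian approximation}

Let $g_i$ be the Riemannian metric of $\omega_i$, and $dv_i$ its volume measure.

\begin{lem}\label{conformal}
There are smooth functions $u_i\ge0$ such that $\|e^{u_i}-1\|_2\to0$ and, for all sufficiently small $\epsilon_i>0$, the metrics
$$h_i=e^{2u_i}g_i+\epsilon_i^2e^{(2-2n)u_i}g_{S^2}$$
on $Y\times S^2$ satisfy $\Ric(h_i)\ge(\lambda-o(1))h_i$.
\end{lem}

\begin{proof}
We omit the index $i$. Choose $\kappa\to\infty$ with $\kappa\delta\to0$. By \eqref{formsmall}, the operator $1-\Delta-\kappa V$ is positive. So the equation
$$(1-\Delta-\kappa V)v_1=1$$
has a smooth positive solution, and $v_1\ge1$ by the maximum principle. Testing $(1-\Delta-\kappa V)(v_1-1)=\kappa V$ with $v_1-1$ gives $\|v_1-1\|_{1,2}\le C\kappa\delta\to0$.

Put $V'=\max(\lambda,0)(v_1^{2/\kappa}-1)$. For large $\kappa$ we have $\kappa V'\le Cv_1^{2/\kappa}\log v_1\le C(v_1-1)^{1/q}$, so $\|\kappa V'\|_q\to0$. Let $v_2$ solve $(1-\Delta)v_2=1+2\kappa V'$. Then $v_2\ge1$, and $v_2\to1$ uniformly by \eqref{sobolev} and Moser iteration. The function $u=\kappa^{-1}\log(v_1v_2)$ satisfies $\|e^u-1\|_2\to0$ and
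\begin{equation}\label{super}
-\Delta u\ge V+V'-\frac2\kappa+\frac\kappa2|\nabla u|^2 .
\end{equation}

Put $\hat g=e^{2u}g$ and $F=(2n-2)u$, so that the warping function is $\epsilon e^{-F/2}$. On vectors tangent to $Y$, the formulas for warped products and conformal changes give
$$\Ric(h)=\Ric(\hat g)+\hat\nabla^2F-\tfrac12dF\otimes dF=\Ric(g)-(\Delta u)g-2n(n-1)\,du\otimes du .$$
By \eqref{super}, this is at least $(\lambda+V'-2/\kappa)g$ for large $\kappa$. If $\lambda\le0$, it is at least $(\lambda-2/\kappa)\hat g$, because $\hat g\ge g$. If $\lambda>0$, it is at least $(\lambda v_2^{-2/\kappa}-2/\kappa)\hat g$. The mixed components of $\Ric(h)$ vanish. On vectors tangent to $S^2$, the Ricci curvature tends to $+\infty$ as $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $d_i$ be the distance of $\hat g_i=e^{2u_i}g_i$, and let $d$ be the distance of $\hat X$. The volume of $h_i$ projects to a multiple of $m_i=e^{2u_i}dv_i$. Taking $\epsilon_i\to0$, it suffices to show that $(Y,d_i,m_i)$ converges to $\hat X$. These weighted manifolds satisfy the curvature-dimension condition with constants $\lambda-1$ and $2n+2$. So the Bishop-Gromov inequality and the segment inequality \cite{CC1} hold uniformly. The measures $m_i$ converge in total variation to the volume measure of $\omega_X$. We claim that $d_i\to d$ in measure on $Y^\circ\times Y^\circ$.

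For the upper bound, fix $x,y\in Y^\circ$ and $\epsilon>0$. For $(x',y')$ near $(x,y)$, choose a smooth family of paths $c_{x',y'}$ in $Y^\circ$ which join $x'$ to $y'$ and have $\omega_X$-length less than $d(x',y')+\epsilon$. We can arrange that $(x',y')\mapsto c_{x',y'}(t)$ is a submersion for each $t$. The length element of $\hat g_i$ converges to that of $\omega_X$ in $L^1_{\rm loc}$. By Fubini's theorem, the lengths of these paths converge in $L^1$ as functions of $(x',y')$. Hence $(d_i-d)_+\to0$ in measure.

The diameter $D$ of $\hat X$ is finite \cite{GPSS1}. So some $d_i$-ball of radius $D+1$ carries all but $o(1)$ of the measure. By the Bishop-Gromov inequality, the diameters of $(Y,d_i)$ are bounded.

For the lower bound, fix $o\in Y^\circ$. Since $\varphi_X$ is bounded, there are cut-off functions $\xi\in C_0^\infty(Y^\circ)$ with $0\le\xi\le1$ for which $\int(|\nabla\xi|^2+1-\xi)\,\omega_X^n$ is arbitrarily small \cite[Lemma 8.2]{GPSS1}. Put $\phi=\xi\,d(o,\cdot)$. Using $u_i\ge0$ and then \eqref{energy}, we get
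$$\limsup_{i\to\infty}\int\big(|\nabla\phi|_{\hat g_i}-1\big)_+^2\,dm_i\le\limsup_{i\to\infty}\int\big(|\nabla\phi|_{g_i}-1\big)_+^2\,dv_i\le D^2\int|\nabla\xi|^2\,\omega_X^n .$$
By the segment inequality,
$$\iint\big(|\phi(x)-\phi(y)|-d_i(x,y)\big)_+\,dm_i\,dm_i\le C\int\big(|\nabla\phi|_{\hat g_i}-1\big)_+\,dm_i .$$
Let $i\to\infty$ and then $\xi\to1$. It follows that $\big(|d(o,x)-d(o,y)|-d_i(x,y)\big)_+\to0$ in measure. Letting $o$ run through a fine finite net in a large compact subset of $Y^\circ$, we obtain $(d-d_i)_+\to0$ in measure. The claim is proved.

Thus $(Y,d_i,m_i)$, with normalized measures, converges to $\hat X$ in the measured Gromov topology. The spaces are uniformly doubling and have bounded diameters, and the measure on $\hat X$ has full support. So the convergence holds in the measured Gromov-Hausdorff topology \cite{GMS}.
\end{proof}

Theorem \ref{three} follows from Theorem \ref{main} and Proposition \ref{exist} i).

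\end{document}
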